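\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\usepackage[nameinlink]{cleveref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmi}{Theorem}
\newtheorem*{conj}{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\crefname{thmi}{Theorem}{Theorems}
\Crefname{thmi}{Theorem}{Theorems}

\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Eis}{\operatorname{Eis}}
\newcommand{\CT}{\operatorname{CT}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\Hck}{\operatorname{Hck}}
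\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\GSpin}{\mathrm{GSpin}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\std}{\mathrm{std}}
\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\scn}{\mathrm{sc}}

\title[Cuspidal sheaves for classical groups]{Cuspidal sheaves and supercuspidal $L$-parameters for classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Takaya and Hamann--Hansen--Scholze conjectured that a sheaf on $\Bun_G$ is killed by all proper geometric constant terms exactly when its $L$-parameters are supercuspidal. We prove this for every quasi-split group of classical type, over every non-archimedean local field. It follows that geometric Eisenstein series generate the expected summands, and that a Fargues--Scholze packet consists of supercuspidal representations only if its parameter is supercuspidal. The proof realizes a Hecke operator inside a Jacquet module for a larger group. It does not use the endoscopic classification.
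\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a quasi-split connected reductive group over a non-archimedean local field $E$. Fargues and Scholze \cite{FS21} attach a semisimple $L$-parameter to each irreducible smooth representation of $G(E)$ by letting Hecke operators act on the category $\D(\Bun_G)$ of $\ov{\bb{Q}}_\ell$-sheaves on the stack of $G$-bundles over the Fargues--Fontaine curve. A supercuspidal representation need not have a supercuspidal parameter. It is therefore natural to ask which property of the representation does correspond to supercuspidality of the parameter.

A conjectural answer comes from the geometric Eisenstein series $\Eis_P$ and constant terms $\CT_P$ studied in \cite{Tak24} and \cite{HHS24}. Every semisimple parameter is induced from a supercuspidal parameter of a Levi subgroup $M$, whose conjugacy class $[M]$ is well defined. This gives a decomposition
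\[\D(\Bun_G)=\bigoplus_{[M]}\D(\Bun_G)_{[M]}.\]
A sheaf is called \emph{cuspidal} if it is killed by $\CT_P$ for all proper parabolic subgroups $P$. Cuspidal sheaves form a subcategory $\D(\Bun_G)_\cusp$, which contains $\D(\Bun_G)_{[G]}$.

\begin{conj}[{\cite[Conjecture 1]{Tak24}, \cite[\S 1.3]{HHS24}}]
We have $\D(\Bun_G)_\cusp=\D(\Bun_G)_{[G]}$.
\end{conj}

We say that $G$ is \emph{of classical type} if each simple factor of its adjoint group is the Weil restriction of an absolutely simple group of type $A$, $B$, $C$ or $D$, other than a trialitarian form of $D_4$. Our main result is the following. There is no condition on the characteristic of $E$, on its residue characteristic, or on the ramification of $G$.

\begin{thmi}\textup{(\Cref{thm:main})}\label{thmi:main}
The conjecture holds for every $G$ of classical type. In particular, let $b\in B(G)$ be basic and let $\pi$ be an irreducible smooth representation of $G_b(E)$. Then the Fargues--Scholze parameter of $\pi$ is supercuspidal if and only if $\CT_P(i^b_!\pi)=0$ for all proper $P$.
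\end{thmi}

One consequence is the automorphic counterpart of Takaya's generation theorem for spectral Eisenstein series \cite[Proposition 3.4]{Tak24}.

\begin{thmi}\textup{(\Cref{cor:gen})}
If $G$ is of classical type, then $\D(\Bun_G)_{[M]}$ is generated by the images of $\D(\Bun_M)_{[M]}$ under the functors $\Eis_P$, where $P$ runs over the parabolic subgroups with Levi subgroup $M$.
\end{thmi}

Another consequence involves only representations and their parameters. It is the characterization of supercuspidal packets proposed in \cite[\S 3.5]{DR09}, for the fibers of the Fargues--Scholze correspondence.

\begin{thmi}\textup{(\Cref{cor:packet})}
Let $G$ be of classical type and let $\varphi$ be the parameter of an irreducible representation of $G_b(E)$ for some basic $b$. Then $\varphi$ is the parameter of an irreducible representation of $G(E)$, and $\varphi$ is supercuspidal if and only if all such representations of $G(E)$ are supercuspidal.
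\end{thmi}

We compare these statements with earlier work. Constant terms for $\GL_2$ were examined in \cite{ALB21}. Assuming a compatibility between Eisenstein series and Hecke operators, Takaya proved the conjecture for $\GL_n$, and its assertion on irreducible representations for $\GSp_4$ over $\bb{Q}_p$. The closest result is due to Hansen and Mann \cite{HM26}. For $p$-adic groups that are ``well-understood'', they build the compact sheaves away from the supercuspidal locus out of Eisenstein series. Their argument uses \cite{HKW22} together with a classical local Langlands correspondence that is known to agree with that of Fargues and Scholze. This agreement is established in \cite{DvHKZ26} for $p$-adic unitary and special orthogonal groups and for $\GSp_4$, by global methods resting on the endoscopic classification. As far as we know, \Cref{thmi:main} is new for symplectic and spin groups of general rank, and for unitary, orthogonal and symplectic groups in positive characteristic. Two recent papers treat neighboring questions. For tame groups in large residue characteristic, Cotner and Feng \cite{CF26} determine which of Yu's representations have supercuspidal parameters. Bertoloni Meli and Koshikawa \cite{BMK26} classify cuspidal sheaves on the spectral side.

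Our proof uses the local Langlands correspondence only for general linear groups. As in the Langlands--Shahidi method \cite{Sha90} and in M\oe glin's theory of Jordan blocks \cite{Moe02}, we view $M=\GL_m\times G$ as a maximal Levi subgroup of a larger classical group $\wt G$. We apply $\Eis_P$ to a cuspidal sheaf on a component of $\Bun_M$ adjacent to the trivial one, and restrict the result to the trivial $\wt G$-bundle. This produces a complex $\Pi$ of representations of $\wt G(E)$. The Jacquet module of $\Pi$ is the cohomology of a Zastava space, in the sense of \cite{BFGM02} and \cite{BG08}, and this space is essentially a $\Gm$-torsor over a Hecke correspondence for $M$. So the Frobenius eigenvalues on a Hecke operator appear as exponents of representations of $\wt G(E)$. Silberger's theorem on reducibility points then forces all these eigenvalues to have the same absolute value. A calculation of $\RHom(\Pi,\Pi)$ shows that they occur with multiplicity one. Along the way we prove, for all $G$, that Hecke operators preserve cuspidal sheaves. This also follows from the compatibility announced in \cite[\S 1.4]{HHS24}.

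We do not prove the conjecture for groups with exceptional or trialitarian factors. The method needs $\GL_m\times G$ to be a maximal Levi subgroup, up to isogeny, for large $m$, and this fails for those groups.

\subsection{The structure of the paper}
\Cref{sec:ct} concerns arbitrary groups and contains the vanishing statements that we need. In \Cref{sec:one}, we analyze the complex $\Pi$ for classical groups. In \Cref{sec:cusp}, we prove the conjecture and derive its consequences.

\subsection*{Notation}
Let $\varpi$ be a uniformizer of $E$ and let $q$ be the order of its residue field. Fix a prime $\ell\nmid q$ and put $\Lambda=\ov{\bb{Q}}_\ell$. We identify $\Lambda$ with $\bb{C}$ so that the chosen square root of $q$ is positive. We use the six-functor formalism of \cite{HHS24}, obtained from \cite{Sch25} by $\ell$-adic realization. It satisfies excision, and on $\Bun_G$ it recovers the category of lisse-\'etale sheaves. Coefficients are $\Lambda$ or a $\Lambda$-algebra. The inclusion of a stratum is denoted by $i^b\colon\Bun_G^b\to\Bun_G$. Parabolic induction, Jacquet modules, $\Eis_P$ and $\CT_P$ are all normalized. The parabolic subgroup opposite to $P=MU$ is $\ov P=M\ov U$.

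\section{Constant terms of cuspidal sheaves}\label{sec:ct}

\subsection{Recollections}
We first list the known results used below. Call a sheaf on $\Bun_G$ \emph{finite} if it is supported on finitely many strata and the total cohomology of each stalk has finite length. Equivalently, it is compact and universally locally acyclic. The center of $G(E)$ acts on all $G$-bundles, and hence on all sheaves.

\begin{enumerate}[label=(R\arabic*),leftmargin=*]
\item The functor $\Eis_P$ is left adjoint to $\CT_{\ov P}$ and preserves compact objects. Both functors are transitive. The constant term of a finite sheaf is finite on each component \cite[Theorem 1.2.1]{HHS24}; see also \cite[\S 2.3]{Tak24}.

\item Let $b\in B(M)$ be basic. If $b$ is basic in $G$, then $\CT_P$ is the Jacquet functor over $\Bun_M^b$. Suppose instead that $M$ is the centralizer of the Newton point of $b$, and choose $P$ so that $\Bun^b_{\ov P}=\Bun_G^b$. Over $\Bun_M^b$, the functors $\CT_{\ov P}$ and $\Eis_{\ov P}$ are $i^{b*}$ and $i^b_!$, up to mutually inverse twists \cite[Lemma 2.9]{Tak24}. By adjunction, $\CT_P\Eis_{\ov P}=\id$ there. The images of $\Eis_P$ are supported on $\Bun_G^{\preceq b}$, and the natural map $\Eis_P\to\Eis_{\ov P}$ is an isomorphism at $b$ \cite[Proposition VII.7.2]{FS21}. Every non-basic point of $\Bun_G$ arises in this way.

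\item Cuspidal sheaves are extended by zero from the basic strata, where they have supercuspidal cohomology. They form a direct factor of $\D(\Bun_G)$ \cite[Theorem 1.3.2]{HHS24}. Hence $\D(\Bun_G)_\cusp$ is a product of supercuspidal Bernstein blocks of the groups $G_b(E)$. By an \emph{irreducible cuspidal sheaf} we mean $i^b_!\pi$ with $\pi$ irreducible in one of these blocks.

\item If $A$ is compact and $f$ is a function on the stack of parameters of $G$, then the actions of $f$ and of its restriction to $M$ on $\Eis_P(A)$ differ by a nilpotent endomorphism. Thus $\Eis_P$ maps $\D(\Bun_M)_{[M]}$ into $\D(\Bun_G)_{[M]}$, and $\D(\Bun_G)_{[G]}\subset\D(\Bun_G)_\cusp$ \cite[\S 3.2]{Tak24}.

\item The Hecke operator $T_V$ preserves finite sheaves and their parameters, and it is adjoint to $T_{V^\vee}$ on both sides. It is the spectral action of a vector bundle on the stack of parameters \cite[Chapters IX and X]{FS21}. Let $f$ be an endomorphism of this bundle, and let $A$ be irreducible with parameter $\varphi$. Since the spectral action is monoidal, the composite
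\[A\to T_{V^\vee}T_VA\xrightarrow{f}T_{V^\vee}T_VA\to A\]
is the trace of $f$ on $V\circ\varphi$. In particular, this trace is zero if $f$ acts as zero on $T_VA$. Taking $f=\id$ shows that $T_VA\neq0$ for $V\neq0$.

\item Parameters are compatible with products, Weil restriction, twists, parabolic induction, and homomorphisms inducing isomorphisms of adjoint groups. For $\GL_n$ they are the semisimplifications of the usual parameters \cite[\S\S IX.6--IX.7]{FS21}.
\end{enumerate}

\subsection{An averaging lemma}
The next lemma is the source of all our vanishing statements. It adapts the familiar device of averaging over the loop group of a unipotent group; compare \cite{Gai15}.

Fix a geometric point $\operatorname{Spa}C$ and a closed point $y$ of the curve $X_C$, with local parameter $\xi$. We write $L^+H\subset LH$ for loop groups at $y$. Let $H\to G$ be a homomorphism from a smooth connected linear algebraic group. Let $\nu$ be a cocharacter of $H$ with non-negative weights on $\operatorname{Lie}H$, and let $H^+\subset H$ be the unipotent subgroup where the weights are positive. Let $Q=M_QU_Q$ be the parabolic subgroup of $G$ defined by $\nu$. We assume that $Q\neq G$ and that $H^+\to U_Q$ is smooth and surjective.

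Let $h\colon\cl{Y}\to\Bun_G$ be a map from an Artin $v$-stack over $C$. We say that $\cl{Y}$ \emph{can be reglued at $y$} if the following conditions hold.
\begin{enumerate}[label=(\alph*)]
\item There is an $L^+H$-torsor $\wt{\cl{Y}}\to\cl{Y}$ which is a reduction of the $G$-bundle on the formal disc at $y$.
\item The action on $\wt{\cl{Y}}$ extends to $LH^+\cdot L^+H$, compatibly with Beauville--Laszlo regluing of the $G$-bundle.
\item At each geometric point, the resulting $Q$-reduction on the disc comes from a $Q$-reduction on the whole curve.
\end{enumerate}

\begin{lem}\label{lem:av}
Suppose that $\cl{Y}$ can be reglued at $y$. Let $A$ be a cuspidal sheaf, and let $\cl{F}$ be the pullback of a sheaf along a map from $\cl{Y}$ which is invariant under regluing. Then $R\Gamma_c(\cl{Y},h^*A\otimes\cl{F})=0$.
\end{lem}
\begin{proof}
Call a smooth map $g$ acyclic if $g_!g^!=\id$. Iterated fibrations in affine spaces or in positive Banach--Colmez spaces are acyclic.

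Put $H^+_n=\nu(\xi)^{-n}L^+H^+\nu(\xi)^n$. This group is normalized by $L^+H$, and $H_n^+/L^+H^+$ is an iterated fibration in affine lines. Let $\cl{Y}_n$ classify a point of $\cl{Y}$ together with a regluing by an element of $H^+_n/L^+H^+$. The two projections $p_1,p_2\colon\cl{Y}_n\to\cl{Y}$ are acyclic. For $K=h^*A\otimes\cl{F}$, put $K_n=p_{2!}p_1^!K$. The closed immersions $\cl{Y}_n\subset\cl{Y}_{n+1}$ make these a direct system, and
\[R\Gamma_c(\cl{Y},K_n)=R\Gamma_c(\cl{Y},p_{1!}p_1^!K)=R\Gamma_c(\cl{Y},K)\]
compatibly with the transition maps. So it suffices to show that the stalk of $K_n$ at any given geometric point vanishes for large $n$.

Up to shift and twist, this stalk is the tensor product of the stalk of $\cl{F}$ with $R\Gamma_c(H^+_n/L^+H^+,h^*A)$. Let $\cl{E}_Q$ be the reduction given by (c), and let $\cl{U}$ be the twist of $U_Q$ by $\cl{E}_Q$. The stack $\cl{N}$ of $\cl{U}$-torsors is a fiber of $\Bun_Q\to\Bun_{M_Q}$. The map to $\Bun_G$ factors as
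\[H_n^+/L^+H^+\to U_{Q,n}/L^+U_Q\to\cl{N}\to\Bun_G,\]
where $U_{Q,n}$ is defined like $H_n^+$. The first map is acyclic.

Let $\cl{U}_n$ be the modification of $\cl{U}$ at $y$ with local sections $U_{Q,n}$. If $\cl{U}^{(j)}$ is the graded piece of $\cl{U}$ of weight $j>0$, then the corresponding piece of $\cl{U}_n$ is $\cl{U}^{(j)}(njy)$. For large $n$ all these bundles have positive slopes. The stack of $\cl{U}_n$-torsors is then the classifying stack of an iterated extension of positive Banach--Colmez spaces. The second map above is a base change of the universal torsor over this stack, so it is acyclic too. Therefore our cohomology group is a shift and twist of $R\Gamma_c(\cl{N},A)$. This is a stalk of $\CT_Q(A)=0$.
\end{proof}

\begin{thm}\label{thm:hecke}
For every $G$, the Hecke operators preserve $\D(\Bun_G)_\cusp$.
\end{thm}
\begin{proof}
Let $A$ be cuspidal and let $P=MU$ be proper. Fix geometric points $\cl{E}_M$ of $\Bun_M$ and $x$ of $\Div^1$. The corresponding stalk of $\CT_P(T_VA)$ is a shift and twist of $R\Gamma_c(\cl{Y},h^*A\otimes\cl{S}_V)$. Here $\cl{Y}$ classifies a $P$-bundle lifting $\cl{E}_M$ and a bounded modification at $x$ of the induced $G$-bundle. The map $h$ records the modified bundle, and $\cl{S}_V$ is the Satake sheaf.

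Choose $y\neq x$, and take $H=P$ and $H^+=U$. Regluing the $P$-bundle at $y$ changes neither $\cl{E}_M$ nor the image in the local Hecke stack at $x$. Condition (c) holds because $G/P$ is proper. Now apply \Cref{lem:av}.
\end{proof}

\begin{cor}\label{cor:move}
If $\varphi$ is the parameter of an irreducible cuspidal sheaf, then every component of $\Bun_G$ carries an irreducible cuspidal sheaf with parameter $\varphi$.
\end{cor}
\begin{proof}
An irreducible $V$ moves components by its central character. Choose $V$ suitably and take a constituent of the image under $T_V$, which is nonzero by (R5).
\end{proof}

\subsection{A geometric lemma}
We now compute the constant terms of an Eisenstein series attached to a cuspidal sheaf on a maximal Levi subgroup.

Let $P=MU$ be a maximal proper parabolic subgroup. Assume that some $w\in G(E)$ normalizes $M$ and conjugates $P$ to $\ov P$. Let $\zeta$ be a nontrivial cocharacter of the center of $M$ with values in $G_{\mathrm{der}}$, and put $z=\zeta(\varpi)$. Then $wzw^{-1}=z^{-1}$. Let
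\[\cl{Z}\subset\Bun_P\times_{\Bun_G}\Bun_{\ov P}\]
be the open substack where the two reductions are generically transversal. Write $\cl{Z}(B)$ for its contribution to $\CT_{\ov P}\Eis_P(B)$.

\begin{prop}\label{prop:geom}
Let $B$ be a cuspidal sheaf on $\Bun_M$ with coefficients in a $\Lambda$-algebra $R$.
\begin{enumerate}
\item If $P'$ is proper and not conjugate to $P$, then $\CT_{P'}\Eis_P(B)=0$.
\item There is an exact triangle $\cl{Z}(B)\to\CT_{\ov P}\Eis_P(B)\to w_*B$.
\item If $z$ acts on $B$ by $\theta\in R^\times$, then $\cl{Z}(B)[(z-\theta)^{-1}]=0$.
\end{enumerate}
\end{prop}
\begin{proof}
A point of $\Bun_P\times_{\Bun_G}\Bun_{P'}$ gives a map from the curve to $P'\backslash G/P$. At a geometric point, its generic value is a double coset defined over $E$, since $E$ is separably closed in the function field of the curve. The condition of landing in the closure of a double coset is closed. We thus obtain a finite stratification by generic relative position.

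Fix a stratum. Conjugate $P'=M'U'$ so that the pair $(P,P')$ is in the given relative position and $M,M'$ contain a common maximal split torus. Suppose first that $Q=M\cap P'$ is proper in $M$. We claim that the stratum contributes zero. Let $\cl{Y}$ be its fiber over a geometric point of $\Bun_{M'}$. For a closed point $y$ of the curve, let $\cl{Y}^y$ be the open substack on which the position at $y$ is the generic one. These substacks cover $\cl{Y}$, so it is enough to prove vanishing on each finite intersection $\cl{Y}^{y_1}\cap\dots\cap\cl{Y}^{y_k}$.

On the disc at $y_1$ we have a reduction to $H=P\cap P'$. Let $\nu$ define $P'$, so that $H^+=P\cap U'$ surjects onto $U_Q$. Regluing by $LH^+$ preserves both reductions, their relative position, and the $M'$-bundle. At a geometric point the $H$-reduction is defined on a Zariski neighborhood of $y_1$, so the $Q$-reduction of the $M$-bundle extends to the curve. The normalizing twist preserves cuspidality of $B$. Hence \Cref{lem:av}, applied to $H\to M$, proves the claim.

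In the remaining strata we have $M\subset P'$, so $P'=P$ or $P'=\ov P$. This proves (1). If $P'=\ov P$, the stratum is $\cl{Z}$. If $P'=P$, it is the closed stratum $\Bun_P$. For $\mathfrak{q}\colon\Bun_P\to\Bun_M$, its contribution is $\mathfrak{q}_!\mathfrak{q}^!B$, by the computation of the dualizing complex in \cite{HI24}. This equals $B$, because the fibers of $\mathfrak{q}$ are built from negative Banach--Colmez spaces and from classifying stacks of positive Banach--Colmez spaces and of $\underline{E}$. All of these have trivial homology. Transporting by $w$ gives (2).

For (3), let $\cl{K}$ be the $!$-pushforward of the constant sheaf along $\cl{Z}\to\Bun_M\times\Bun_M$. The pair $(z,z)$ acts trivially on the product of the two normalizing twists. So $z$ acts on $\cl{Z}(B)$ through the product of $\theta$ and the action of $(z,z)$ on $\cl{K}$. The locus $D$ where transversality fails is the divisor of a determinant, which gives a map $\cl{Z}\to\coprod_d\Div^d$. It suffices to show that $(z,z)$ acts unipotently on $R\Gamma_c(\cl{Z}_0,\Lambda)$, for each geometric fiber $\cl{Z}_0$ over $\Bun_M\times\Bun_M\times\Div^d$.

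Away from $D$ the $G$-bundle has an $M$-structure. We can therefore reglue it at a point $x\in D$ by $\zeta(a)$, for $a\in L_x^+\Gm$. This preserves both reductions and, canonically, both $M$-bundles. So $\prod_{x\in D}L^+_x\Gm$ acts on $\cl{Z}_0$, and $\varpi$ acts as $(z,z)^{\pm1}$. Every point of $L_x^+\Gm$ has the form $[s](1+\xi c)$, where $[s]$ is a Teichm\"uller lift. The factor $1+\xi c$ is joined to $1$ by the affine line $s'\mapsto1+[s']\xi c$, so it acts trivially on cohomology. The factor $[s]$ belongs to an action of $\Gm$, so it acts unipotently.
\end{proof}

\section{Eisenstein series in degree one}\label{sec:one}

\subsection{Classical groups as Levi subgroups}\label{ssc:setup}
Throughout this section, $G$ is one of the following quasi-split groups:
\[\mathrm{U}_n\ (n\geq3),\qquad\GSpin_n\ (n\geq7),\qquad\Sp_{2n}\ (n\geq2).\]
Let $E'$ be the quadratic extension defining $G$ in the first case, and put $E'=E$ otherwise. Write $W'$ for the Weil group of $E'$, $I'$ for its inertia subgroup, $F$ for a geometric Frobenius element, and $q'$ for the order of the residue field.

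Let $\bV$ be the hermitian, quadratic or symplectic space of $G$. Fix $m\geq1$ and add a hyperbolic space $\bH\oplus\bH'$, with $\bH$ and $\bH'$ isotropic of dimension $m$. Let $\wt G$ be the group of the same kind attached to $\bH\oplus\bV\oplus\bH'$. The stabilizers $P$ of $\bH$ and $\ov P$ of $\bH'$ are conjugate maximal parabolic subgroups with Levi subgroup
\[M=\Res_{E'/E}\GL_m\times G.\]
See \cite{AS06} for the spin case. Choose $w$ and $z$ as in \Cref{prop:geom}.

Let $\std$ be the standard representation of $\widehat G\rtimes W'$. Let $\alpha$ be a simple root of $\wt G$ outside $M$. The irreducible representations of $\widehat M\rtimes W'$ with extremal weight $\pm\alpha^\vee$ are $\Hom(\std_m,\std)$ and its dual, for a suitable choice of $\alpha$ in the unitary case. We write $r$ for the one that occurs in \Cref{prop:zastava}. Which one it is depends on sign conventions and will not matter.

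The kernel of $\pi_0\Bun_M\to\pi_0\Bun_{\wt G}$ is freely generated by $\alpha^\vee$. Let $\Bun_M^{(d)}$ be the component in this kernel on which the vector bundle attached to $\bH$ has degree $-d$. The element $w$ exchanges $\Bun_M^{(d)}$ and $\Bun_M^{(-d)}$. Let $b$ be the basic point of $\Bun_M^{(1)}$. Then $P$ and $b$ are as in the second case of (R2).

\subsection{The Zastava space}
Let $\cl{Z}^{(1)}$ be the part of $\cl{Z}$ where the $P$-reduction lies over $\Bun_M^{(1)}$ and the $\ov P$-reduction lies over $\Bun_M^{(0)}$. Let $\Hck$ be the stack of modifications bounded by $r$ between these two components, with leg in $\Div^1_{E'}$.

\begin{prop}\label{prop:zastava}
The map from $\cl{Z}^{(1)}$ to $\Bun_M\times\Bun_M$ factors through a map $f\colon\cl{Z}^{(1)}\to\Hck$, and there is an exact triangle
\[\Lambda[-1]\to f_!\Lambda\to\Lambda(-1)[-2],\]
where $\Lambda(1)$ is the cyclotomic character of $W'$. The Satake sheaf of $r$ is a shift and twist of the constant sheaf on $\Hck$.
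\end{prop}
\begin{proof}
A point of $\cl{Z}^{(1)}$ gives a bundle $\wt{\cl{V}}$ on the curve for $E'$, with isotropic subbundles $\cl{H}$ and $\cl{H}'$. The map $\cl{H}\to\wt{\cl{V}}/\cl{H}'^{\perp}$ has determinant of degree one, so it degenerates at a single point $x\in\Div^1_{E'}$. Away from the image of $x$ the reductions are transversal and identify the two $M$-bundles. This defines a modification.

Work $v$-locally on $\Bun_M^{(0)}\times\Div^1_{E'}$, and trivialize the $M$-bundle on the formal disc at $x$. Let $\bb{B}^+$ be the ring of this disc and put $\bb{B}=\bb{B}^+[1/\xi]$. By Beauville--Laszlo gluing, the fiber of $\cl{Z}^{(1)}$ consists of the classes $u\in\ov U(\bb{B}^+)\backslash\ov U(\bb{B})$ for which $u\bH$ is the graph of a map $\bH\to\bV\oplus\bH'$ with a simple pole and a residue of rank one. In the unitary case the group is general linear over $\bb{B}^+$. There we also require that $u(\bH\oplus\bV)$ have no pole, which expresses that nothing degenerates at the conjugate of $x$.

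The kernel of the residue is a point of $\bb{P}^{m-1}$, and it gives the modification of the $\GL_m$-bundle. Choose a basis $h_1,\dots,h_m$ of $\bH\otimes\bb{B}^+$ whose last $m-1$ members lift a basis of this kernel. After multiplying by $\ov U(\bb{B}^+)$, we may assume that $u$ fixes $h_2,\dots,h_m$. In the unitary case we may also assume that $u$ fixes $\bV$ and preserves $\bH\oplus\bV$. This reduces us to $m=1$. Thus
\[uh_1=h_1+v+ch_1',\qquad v\in\xi^{-1}\bV_0,\quad c\in\xi^{-1}\bb{B}^+,\]
where $\bV_0=\bV\otimes\bb{B}^+$, and $v$ and $c$ are not both integral. Let $\ov v$ be the residue of $v$. The center of $\GL_m$ acts, up to inversion, with weight one on $v$ and weight two on $c$.

In the unitary case $c=0$, and the class of $u$ is given by any nonzero $\ov v$. In the orthogonal case $-c$ is the value of the quadratic form on $v$, and the class of $u$ is given by any nonzero isotropic $\ov v$. In both cases $r$ is minuscule, and the $G$-bundle is modified along the line through $\ov v$. Hence $f$ is a $\Gm$-torsor and the assertions follow.

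In the symplectic case $v$ and $c$ are independent, and are taken modulo the integral Heisenberg group. The new lattice in $(uh_1)^\perp/uh_1\cong\bV\otimes\bb{B}$ is
\[\bV_1=\{y-av \mid y\in\bV_0,\ a\in\bb{B}^+,\ \langle v,y\rangle-ac\in\bb{B}^+\}.\]
If $\ov v=0$, then $\bV_1=\bV_0$ and the class of $u$ is given by the nonzero residue of $c$. Suppose that $\ov v\neq0$. Then $\bV_0\cap\bV_1=\{y\in\bV_0\mid\langle v,y\rangle\in\bb{B}^+\}$ has colength one in $\bV_0$ and determines the line through $\ov v$. For fixed $v$, as the residue of $c$ varies, $\bV_1$ runs exactly once through the self-dual lattices other than $\bV_0$ that contain this intersection. So $f$ maps onto $\Hck$, and each geometric fiber is one $\Gm$-orbit with stabilizer $1$ or $\mu_2$.

The pairs $(v,c)$ modulo the Heisenberg group form an $\bb{A}^1$-torsor over the space of residues $\ov v$, and $\Gm$ contracts this space to the origin. So the action on the complement of the origin is proper, and a quasicompact subset meets every orbit. By the criteria on geometric points in \cite[Lemmas 12.5 and 12.11]{Sch17}, the map $\cl{Z}^{(1)}/\mu_2\to\Hck$ is a torsor under $\Gm/\mu_2\cong\Gm$. Passing to the quotient by $\mu_2$ does not change $f_!\Lambda$, since on each fiber it is the identity or the squaring map of $\Gm$. This gives the triangle. Finally, all weights of $r$ have multiplicity one, so its intersection complex has stalks of rank one \cite{Lus83}, \cite{Zhu17}. It is therefore a shifted constant sheaf.
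\end{proof}

Fix an irreducible cuspidal sheaf $B$ on $\Bun_M^b$, with central character $\omega$. Put $R=\Lambda[t^{\pm1}]$, and let $\chi_t=t^{\operatorname{val}\circ\det}$ be the universal unramified character of $\GL_m(E')$. We also view $\chi_t$ as a local system on $\Bun_M$. It is trivial on the center of $\wt G(E)$. Put
\[\cl{B}=B\otimes\chi_t,\qquad\Pi=i^{1*}\Eis_P(\cl{B}).\]
Thus $\Pi$ is a complex of smooth $R[\wt G(E)]$-modules. The element $z$ acts on $\cl{B}$ by $\theta=\omega(z)t^k$, for some integer $k\neq0$. Write $J$ for the Jacquet functor along $\ov P$.

By \Cref{thm:hecke}, $T_rB$ is a finite cuspidal sheaf on $\Bun_M^{(0)}$. Its cohomology groups are supercuspidal representations of $M(E)$ with central character $\omega$, so they are semisimple. They carry a commuting action of $W'$, which we regard as a Weil--Deligne representation. Let $\cl{V}^j$ be the invariants in $H^j(T_rB)$ of the smooth action of $I'$. Let $\cl{V}^j_\lambda$ be the generalized eigenspace of $F$ with eigenvalue $\lambda$, and put $\cl{V}_\lambda=\bigoplus_j\cl{V}^j_\lambda$. The monodromy operator $N$ maps $\cl{V}^j_\lambda$ to $\cl{V}^j_{\lambda/q'}$.

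\begin{cor}\label{cor:jacquet}
There is a function $t(\lambda)=c_0\lambda^{\pm1}$, with $c_0\in\bb{R}^\times$, which depends only on $G$ and $m$ and has the following property. After a fixed shift of $\Pi$, there is an exact triangle
\[K\to J(\Pi)\to K'[-1]\]
of complexes with total cohomology of finite length, such that $z$ acts as $\theta$ on the cohomology of $K$ and $K'$. Denote the generalized eigenspace of $t$ with eigenvalue $t(\lambda)$ by a subscript $\lambda$. Then $H^j(K')_\lambda\cong H^j(K)_{\lambda/q'}$, and there are exact sequences
\[0\to(\cl{V}^{j-1}/N\cl{V}^{j-1})_{\lambda/q'}\to H^j(K)_\lambda\to\ker(N|\cl{V}^j)_\lambda\to0.\]
These maps are $M(E)$-equivariant once the actions on $K$ and $K'$ are twisted by $\chi_t^{-1}$.
\end{cor}
\begin{proof}
The sheaf $w_*\cl{B}$ lives on $\Bun_M^{(-1)}$. By \Cref{prop:geom}, $J(\Pi)$ is therefore the restriction of $\cl{Z}(\cl{B})$ to the trivial stratum. On $\Hck$, the two pullbacks of $\chi_t$ differ by the unramified character of $W'$ sending $F$ to $t^{\pm1}$. This is the geometric form of local class field theory \cite[\S II.2.1]{FS21}. In the same way, the normalizing twists combine to an unramified character with real values.

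By \Cref{prop:zastava}, we get the required triangle with
\[K=R\Gamma(W',T_rB\otimes\epsilon_t)\otimes\chi_t\]
up to shift. Here $\epsilon_t$ is unramified, and $\epsilon_t(F)$ is a real multiple of $t^{\pm1}$. The complex $K'$ is given by the same formula with $\epsilon_t(-1)$ in place of $\epsilon_t$. The operator $\epsilon_t(F)F-1$ is injective on $H^j(I',T_rB)\otimes R$. Its cokernel is $H^j(I',T_rB)$, with $t$ acting as $c_0F^{\pm1}$. It remains to recall that $H^0(I',-)=\ker N$ and $H^1(I',-)=(\operatorname{coker}N)(-1)$ on smooth inertia invariants.
\end{proof}

\subsection{Frobenius weights}
We now use the fact that $J(\Pi)$ is a Jacquet module. For an irreducible supercuspidal representation $\sigma$ of $M(E)$, let $I(\sigma)$ be its parabolic induction to $\wt G(E)$, and put $e(\sigma)=\log|\omega_\sigma(z)|$. The function $e$ identifies the \emph{ray} $\{\sigma\otimes\chi_u\mid u>0\}$ with $\bb{R}$. We need the following theorem of Harish-Chandra and Silberger \cite[\S 5.4]{Sil79a}, \cite[Lemmas 1.2 and 1.3]{Sil80}.

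\begin{enumerate}[label=(S),leftmargin=*]
\item Suppose that a ray contains a member with $e\neq0$ whose induction is reducible. Then its member $\sigma_0$ with $e=0$ satisfies $w\sigma_0\cong\sigma_0$, and $I(\sigma_0)$ is irreducible. Exactly two members of the ray have reducible induction, and their values of $e$ are opposite.
\end{enumerate}
At such a reducibility point, $I(\sigma)$ has two constituents, with Jacquet modules $\sigma$ and $w\sigma$. One of them is essentially square-integrable \cite[\S\S 6.5 and 7.1]{Cas95}.

\begin{lem}\label{lem:rankone}
Let $Y=H^j(\Pi)$. Let $J'$ be the summand of $J(Y)$ on which $t$ has a given generalized eigenvalue and all constituents are isomorphic to a given $\sigma$. Suppose that $J'\neq0$.
\begin{enumerate}
\item If $e(\sigma)\neq0$, then $I(\sigma)$ is reducible.
\item If $w\sigma\cong\sigma$ and $I(\sigma)$ is irreducible, then $z\neq\theta$ on $J'$.
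\end{enumerate}
\end{lem}
\begin{proof}
The functor $J$ is exact and faithful on the Bernstein block of $(M,\sigma)$, so the component of $Y$ in this block has finite length. Choose in it an irreducible subrepresentation $\delta$ with cuspidal support $\sigma$, on which $t$ acts by the given scalar.

By \Cref{cor:jacquet}, $z-\theta$ is nilpotent on $J(Y)$, so $z$ has a single eigenvalue on $J(\delta)$. If $e(\sigma)\neq0$, it has two eigenvalues on $J(I(\sigma))$. This proves (1).

In case (2) we have $\delta=I(\sigma)$, and $J(\delta)\subset J'$ is an extension of $\sigma$ by itself. It is not split, by Frobenius reciprocity. If $z$ acted on it by a scalar, then a cocompact subgroup of the center of $M(E)$ would act by a character. Since $\sigma$ is supercuspidal, the extension would split.
\end{proof}

\begin{prop}\label{prop:weights}
If $\sigma$ is a constituent of $\cl{V}_\lambda$, then $\sigma\otimes\chi_{t(q'\lambda)}$ is $w$-invariant. In particular, all eigenvalues of $F$ on $\bigoplus_j\cl{V}^j$ have the same absolute value, and $N=0$ on this space.
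\end{prop}
\begin{proof}
The second assertion follows from the first, because $w$-invariance gives $|\omega(z)\,t(q'\lambda)^k|=1$.

For the first, pass everywhere to $\sigma$-isotypic parts, after twisting by $\chi_t^{-1}$ as in \Cref{cor:jacquet}. Keep only the eigenvalues $\lambda q'^a$ with $a\in\bb{R}$. We call $a$ the \emph{weight} and use it as a subscript. The representations $\sigma\otimes\chi_{t(\lambda q'^a)}$ form a ray, on which $e$ is an affine function of $a$. Let $c$ be the weight where $e=0$. Writing $J^j=H^j(J(\Pi))$, we have exact sequences
\begin{equation}\label{eq:les}
H^{j-2}(K)_{a-1}\to H^j(K)_a\to J^j_a\to H^{j-1}(K)_{a-1}\to H^{j+1}(K)_a.
\end{equation}
If one of the two maps adjacent to $J^j_a$ is zero, then $z=\theta$ on $J^j_a$.

Let $a_-$ and $a_+$ be the smallest and largest weights in $\bigoplus_j\cl{V}^j$. Since $N$ lowers weights by one, the smallest and largest weights of $K$ are $a_-$ and $a_++1$. By \eqref{eq:les}, both $a_-$ and $a_++2$ occur in $J(\Pi)$, and $z=\theta$ in these weights. At least one of them differs from $c$, so (S) applies by \Cref{lem:rankone}(1). By \Cref{lem:rankone}(2), both differ from $c$, so they are the two reducibility points. Hence
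\begin{equation}\label{eq:sym}
2c=a_-+a_++2.
\end{equation}
Moreover, every weight of $J^j$ lies in $\{a_-,c,a_++2\}$, and $z\neq\theta$ on $J^j_c$ unless this space is zero.

Let $d$ be the smallest degree with $\cl{V}^d\neq0$. Then $H^j(K)=0$ for $j<d$, and
\[J^d=H^d(K)=\ker(N|\cl{V}^d).\]
On this space $z=\theta$ and the weights are at most $a_+$. So its only weight is $a_-$.

Let $a'$ be the largest weight of $\cl{V}^d$. Then $H^{d+1}(K)_{a'+1}$ is nonzero, and it injects into $J^{d+1}$. Since $a_-<a'+1<a_++2$, we must have $a'+1=c$. Thus $J^{d+1}_c\neq0$, and $z\neq\theta$ on it. By \eqref{eq:les}, this forces $H^d(K)_{c-1}\neq0$, so $c-1=a_-$. Now \eqref{eq:sym} gives $a_+=a_-$. The weight $0$ occurs by hypothesis, so $c=1$, and the assertion follows from (S).
\end{proof}

\subsection{Multiplicity one}
The remaining information comes from the way $\Pi$ glues two strata of $\Bun_{\wt G}$. We write $\cl{V}_\lambda(B)$ when we need to indicate the dependence on $B$.

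\begin{prop}\label{prop:irr}
If $\cl{V}_\lambda(B)\neq0$, then it is an irreducible representation of $M(E)$. If $B'$ is another irreducible cuspidal sheaf on $\Bun_M^b$ and $\cl{V}_\lambda(B')\cong\cl{V}_\lambda(B)\neq0$, then $B'\cong B$.
\end{prop}
\begin{proof}
By \Cref{cor:jacquet} and \Cref{prop:weights}, the total cohomology of $J(\Pi)$ at each of the points $t(\lambda)$ and $t(q'^2\lambda)$ is a twist of $\cl{V}_\lambda$, and $z$ acts on it as $\theta$. The values of $\log|\theta|$ at these two points are opposite and nonzero. Let $t_1$ be the point at which Casselman's criterion for square-integrability holds. Let $\cl{O}$ be the local ring of $R$ at $t_1$, and extend all coefficients to $\cl{O}$. Then $\theta-\theta^{-1}$ is a unit.

We first determine the support of $\Eis_P(\cl{B})$. By (R2) and \Cref{prop:geom}(1), a non-basic point of the support is the image of the basic point of some $\Bun_M^{(d)}$ with $d\neq0$. It also lies in $\Bun_{\wt G}^{\preceq b}$. So $d=\pm1$, and the point is $b$. We obtain an exact triangle
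\begin{equation}\label{eq:tri}
i^1_!\Pi\to\Eis_P(\cl{B})\to\Eis_{\ov P}(\cl{B}).
\end{equation}

Let $B'$ be an irreducible cuspidal sheaf on $\Bun_M^b$ with central character $\omega$, and define $\cl{B}'$ and $\Pi'$ accordingly. By (R2), $\RHom(\Eis_P\cl{B}',i^1_!\Pi)=0$. So \eqref{eq:tri} for $B'$ and second adjointness give
\[\RHom(\Pi',\Pi)=\RHom(\Eis_{\ov P}\cl{B}',i^1_!\Pi)[1]=\RHom(\cl{B}',\CT_P\,i^1_!\Pi)[1].\]
Now apply $\CT_P$ to \eqref{eq:tri} and restrict to $\Bun_M^b$. The last term becomes $\cl{B}$. By \Cref{prop:geom}, the middle term is an extension of $\cl{B}$ by $w_*\cl{Z}(\cl{B})$, and $z-\theta^{-1}$ is locally nilpotent on the latter. Thus $z-\theta$ is invertible on $w_*\cl{Z}(\cl{B})$. The extension therefore splits, and this summand is orthogonal to $\cl{B}'$. The remaining map $\cl{B}\to\cl{B}$ is multiplication by some $\mu\in\cl{O}$. We conclude that
\begin{equation}\label{eq:end}
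\RHom_{\cl{O}}(\Pi',\Pi)\cong\RHom_\Lambda(B',B)\otimes_\Lambda\operatorname{cone}(\mu\colon\cl{O}\to\cl{O}).
\end{equation}

Take $B'=B$. The sum of the components of $\Pi$ in the Bernstein blocks attached to $M$ is nonzero, and it has total cohomology of finite length. The projector onto it is a nonzero torsion element of $\End_{\cl{O}}(\Pi)$. Hence $\mu\neq0$. By \eqref{eq:end}, $\Pi$ has no negative self-extensions, and $\End_{\cl{O}}(\Pi)=\cl{O}/\mu$ is a local ring. So $\Pi$ is indecomposable. In particular it equals the above summand, and all its constituents have the same cuspidal support.

Each $H^j(\Pi)$ has a central character and satisfies Casselman's criterion. It is therefore unitarizable up to twist, and so semisimple. Thus $H^j(\Pi)=\delta\otimes S^j$, where $\delta$ is the square-integrable representation with the given cuspidal support and the $S^j$ are $\cl{O}$-modules of finite length. Since $J(\delta)$ is irreducible and $z=\omega(z)t^k$ on $J(\delta)\otimes S^j$, each $S^j$ is killed by $t-t_1$. If two of the $S^j$ were nonzero, a nonzero map from the top cohomology of $\Pi$ to the bottom one would give a negative self-extension. So only one $S^j$ is nonzero. It has dimension one because $\End_{\cl{O}}(\Pi)$ is local. Hence $\cl{V}_\lambda$ is a twist of the irreducible representation $J(\delta)$.

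Finally, if $\cl{V}_\lambda(B')\cong\cl{V}_\lambda(B)$, then $B'$ has central character $\omega$, and $\Pi'$ and $\Pi$ are shifts of the same $\delta$. By \eqref{eq:end} we get $\RHom(B',B)\neq0$, so $B'\cong B$.
\end{proof}

\begin{thm}\label{thm:levi}
Let $\varphi_M$ be the parameter of an irreducible cuspidal sheaf on $\Bun_M$, and suppose that $n_0=\dim(r\circ\varphi_M)^{W'}$ is nonzero. Then $n_0=1$, and the twist of $\varphi_M$ by $\chi_{t(q')}$ is $w$-invariant.
\end{thm}
\begin{proof}
By \Cref{cor:move}, we may assume that the sheaf is $B$ as above. Let $\Sigma$ be the finite set consisting of $B$ and the constituents of $T_{r^\vee}T_rB$. Its members are irreducible cuspidal sheaves on $\Bun_M^b$ with parameter $\varphi_M$.

Choose $p\in\Lambda[W']$ which acts as the projector onto the invariants on $r\circ\varphi_M$, and also on every irreducible $W'$-constituent of $H^*(T_rB')$ for $B'\in\Sigma$. Let $p^*$ be its image under $\gamma\mapsto\gamma^{-1}$. Endomorphism algebras of finite sheaves are finite-dimensional. After replacing $p$ by a polynomial in $p$, we may therefore assume that $p$ is idempotent on each $T_rB'$, and that $p^*$ is idempotent on $T_{r^\vee}T_rB$.

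The summand $pT_rB'$ has the same constituents as $\cl{V}_1(B')$. It is nonzero by (R5), since the trace of $p$ is $n_0$. Applying \Cref{prop:weights} with $\lambda=1$ now proves the $w$-invariance. By \Cref{prop:irr}, the objects $pT_rB'$ are shifts of pairwise non-isomorphic irreducible supercuspidal representations.

Put $Y=p^*T_{r^\vee}(pT_rB)$. Adjunction gives
\[\RHom(B',Y)=\RHom(pT_rB',pT_rB).\]
This is zero for $B'\not\cong B$. For $B'=B$ it has the same total dimension as $\RHom(B,B)$. Indeed, the self-extensions of an irreducible supercuspidal representation form an exterior algebra on $s$ generators, where $s$ is the split rank of the center. On the other hand, coevaluation and evaluation give maps $B\to Y\to B$ with composite $n_0\neq0$. So $Y=B\oplus Y'$, where $\RHom(B',Y')=0$ for every $B'\in\Sigma$. All constituents of the finite sheaf $Y'$ lie in $\Sigma$, so $Y'=0$.

Consider the endomorphisms $g=p^*\otimes p$ and $h=g\circ\mathrm{coev}\circ\mathrm{ev}\circ g$ of the vector bundle attached to $r^\vee\otimes r$. Since $Y=B$, the endomorphism $n_0g-h$ acts as zero on $T_{r^\vee}T_rB$. Its trace at $\varphi_M$ is $n_0^3-n_0$. By (R5) this is zero, so $n_0=1$.
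\end{proof}

\section{Cuspidal supports}\label{sec:cusp}

\subsection{Proof of the conjecture}
We begin with the groups of \Cref{ssc:setup}, and then pass to arbitrary groups of classical type.

\begin{prop}\label{prop:classical}
Let $G$ be $\GL_n$ or one of the groups in \Cref{ssc:setup}. If $\pi$ is an irreducible representation of $G(E)$ and $i^1_!\pi$ is cuspidal, then its parameter $\varphi$ is supercuspidal.
\end{prop}
\begin{proof}
For $\GL_n$, the representation $\pi$ is supercuspidal by (R3), so the claim follows from (R6).

In the other cases, we define an involution $\tau\mapsto\tau^*$ on representations of $W'$. It is the conjugate dual for unitary groups and the dual for symplectic groups. For $\GSpin_n$, it is the dual twisted by the similitude character of $\varphi$. Then $(\std\circ\varphi)^*\cong\std\circ\varphi$. If $\varphi$ factors through a proper Levi subgroup, then $\std\circ\varphi$ contains $\tau\oplus\tau^*$ for some irreducible $\tau$. So it suffices to show that each irreducible constituent $\tau$ of $\std\circ\varphi$ has multiplicity one and satisfies $\tau^*\cong\tau$.

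Put $m=\dim\tau$, and let $\rho$ be the supercuspidal representation of $\GL_m(E')$ with parameter $\tau$. The sheaf $i^1_!\rho$ is cuspidal by (R4). By the K\"unneth formula, $i^1_!(\rho\boxtimes\pi)$ is a cuspidal sheaf on $\Bun_M$. For its parameter $\varphi_M=(\tau,\varphi)$, the dimension of $(r\circ\varphi_M)^{W'}$ is the multiplicity of $\tau$ in $\std\circ\varphi$. By \Cref{thm:levi}, this multiplicity is one.

The element $w$ replaces the first component of $\varphi_M$ by its image under $*$. So \Cref{thm:levi} also gives $(\tau\eta)^*\cong\tau\eta$, where $\eta$ is an unramified character with real values that depends only on $G$ and $m$. The same holds for the constituent $\tau^*$. These two relations say that $\tau^*\cong\tau\eta^2$ and $\tau^*\cong\tau\eta^{-2}$. Taking determinants gives $\eta^{4m}=1$. Hence $\eta^2=1$ and $\tau^*\cong\tau$.
\end{proof}

From now on, $G$ is again an arbitrary quasi-split group. Let $G_\scn$ be the simply connected cover of its derived group. The restriction of an irreducible representation of $G(E)$ to $G_\scn(E)$ is a finite direct sum of irreducible representations, which are conjugate under $G(E)$ \cite{Sil79b}.

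\begin{lem}\label{lem:isog}
Let $\pi$ be an irreducible representation of $G(E)$, and let $\pi_0$ be a constituent of its restriction to $G_\scn(E)$. The parameter of $\pi$ is supercuspidal if and only if that of $\pi_0$ is. If $i^1_!\pi$ is cuspidal, then so is $i^1_!\pi_0$. The converse holds if $G_{\mathrm{der}}=G_\scn$.
\end{lem}
\begin{proof}
The first assertion follows from (R6). Let $g\colon\Bun_{G_\scn}\to\Bun_G$ be the natural map. The trivial bundle is the only basic point of $\Bun_{G_\scn}$, so $g^*i^1_!\pi=i^1_!(\pi|_{G_\scn(E)})$. This sheaf is cuspidal if and only if $i^1_!\pi_0$ is.

Let $P_0$ and $M_0$ be the preimages of $P$ and $M$ in $G_\scn$, and let $g_M\colon\Bun_{M_0}\to\Bun_M$ be the induced map. We have $\Bun_{P_0}=\Bun_{M_0}\times_{\Bun_M}\Bun_P$, so $\CT_{P_0}g^*=g_M^*\CT_P$ by base change. This proves the second assertion. Suppose that $G_{\mathrm{der}}=G_\scn$. Then $\CT_P(i^1_!\pi)$ is supported on $M$-bundles whose induced $G/G_{\mathrm{der}}$-bundle is trivial. All of these lie in the image of $g_M$, which proves the converse.
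\end{proof}

\begin{thm}\label{thm:main}
If $G$ is of classical type, then $\D(\Bun_G)_\cusp=\D(\Bun_G)_{[G]}$.
\end{thm}
\begin{proof}
One inclusion is (R4). The projector onto $\D(\Bun_G)_{[G]}$ acts on each Bernstein block by $0$ or $1$. By (R3), it is enough to show that every irreducible cuspidal sheaf has a supercuspidal parameter. By \Cref{cor:move}, we may assume that the sheaf is $i^1_!\pi$.

By \Cref{lem:isog}, we may replace $G$ by $G_\scn$. This is a product of Weil restrictions of absolutely simple groups. The stacks of bundles and their constant terms are compatible with products and Weil restriction, and so are parameters by (R6). We may thus assume that $G$ is absolutely simple and simply connected. It is then the derived group of one of the groups $G'$ in \Cref{prop:classical}.

Let $\pi'$ be an irreducible quotient of the compact induction of $\pi$ to $G'(E)$. Its restriction to $G(E)$ contains $\pi$. By \Cref{lem:isog}, $i^1_!\pi'$ is cuspidal. Its parameter is supercuspidal by \Cref{prop:classical}, and hence so is that of $\pi$.
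\end{proof}

\subsection{Consequences}
Levi subgroups of a group of classical type are again of classical type. Let $A\neq0$, and let $P$ be minimal among the parabolic subgroups with $\CT_{\ov P}(A)\neq0$, allowing $P=G$. Then $\CT_{\ov P}(A)$ is cuspidal by transitivity, so \Cref{thm:main} applies to it. Both corollaries follow from this observation.

\begin{cor}\label{cor:gen}
Let $G$ be of classical type. Then $\D(\Bun_G)_{[M]}$ is generated under colimits by the categories $\Eis_P(\D(\Bun_M)_{[M]})$, where $P$ runs over the parabolic subgroups with Levi subgroup $M$.
\end{cor}
\begin{proof}
These categories lie in $\D(\Bun_G)_{[M]}$ by (R4). We must show that every nonzero $A\in\D(\Bun_G)_{[M]}$ receives a nonzero map from one of them. Choose $P'=M'U'$ minimal with $A'=\CT_{\ov{P'}}(A)\neq0$. Then $A'\in\D(\Bun_{M'})_{[M']}$, and the counit $\Eis_{P'}(A')\to A$ is nonzero. By (R4) we have $[M']=[M]$, which proves the claim.
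\end{proof}

\begin{cor}\label{cor:packet}
Let $G$ be of classical type, and let $\varphi$ be the parameter of an irreducible representation $\pi$ of $G_b(E)$ with $b$ basic. Then $\varphi$ is induced from a supercuspidal parameter of a Levi subgroup $M$, which is the parameter of a supercuspidal representation of $M(E)$. Consequently, $\varphi$ is the parameter of some irreducible representation of $G(E)$. All such representations are supercuspidal if and only if $\varphi$ is supercuspidal.
\end{cor}
\begin{proof}
Choose $P=MU$ minimal with $\CT_{\ov P}(i^b_!\pi)\neq0$. This sheaf is cuspidal, and it is finite on each component by (R1). So there is an irreducible cuspidal sheaf $B$ on $\Bun_M$ with
\[\RHom(\Eis_P(B),i^b_!\pi)=\RHom(B,\CT_{\ov P}(i^b_!\pi))\neq0.\]
Its parameter $\varphi_M$ is supercuspidal by \Cref{thm:main}, and it induces $\varphi$ by (R4). By \Cref{cor:move}, $\varphi_M$ is also the parameter of a supercuspidal representation $\sigma$ of $M(E)$.

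The constituents of the parabolic induction of $\sigma$ have parameter $\varphi$ by (R6). If $\varphi$ is not supercuspidal, then $M\neq G$ and these constituents are not supercuspidal. Conversely, the parameter of a non-supercuspidal representation factors through a proper Levi subgroup, again by (R6).
\end{proof}

\end{document}
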